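\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Oder}{\Omega^{\C,{\rm der}}}

\title{Klemm--Pandharipande Conjecture in Genus One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

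\begin{abstract}
For every projective Calabi--Yau fourfold, we prove that the genus one Gopakumar--Vafa type invariants of Klemm and Pandharipande are integers. The proof compares Gromov--Witten invariants with the integer counts given by the Fukaya--Ono--Parker perturbations of Bai and Xu. The difference between the two obeys a universal formula, whose coefficients are controlled by two local models. The same method shows that in every dimension $n\geq 3$, the exponential of $24$ times the genus one potential of a projective Calabi--Yau $n$-fold has integer coefficients.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective fourfold with trivial canonical bundle. Let $A\subset H_2(X;\Z)$ be the monoid of effective curve classes, and write $A_+=A\setminus\{0\}$. For $\beta\in A_+$, the moduli space of stable maps $\Mbar_{g,k}(X,\beta)$ has virtual complex dimension $1-g+k$. The Gromov--Witten theory of $X$ is therefore concentrated in genus zero and one, and its basic invariants are
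\[
N_{0,\beta}=\ev_*[\Mbar_{0,1}(X,\beta)]^\vir\in H_4(X;\Q),\qquad
N_{1,\beta}=\deg\,[\Mbar_{1,0}(X,\beta)]^\vir\in\Q .
\]

Klemm and Pandharipande \cite{KP} proposed a way to remove the contributions of multiple covers and contracted components. In genus zero, classes $n_{0,\beta}\in H_4(X;\Q)$ are defined by
\begin{equation}\label{eq:AM}
N_{0,\beta}=\sum_{d\gamma=\beta}\frac1{d^2}\,n_{0,\gamma}.
\end{equation}
Write $n_{0,\gamma}\cdot n_{0,\delta}$ for the intersection number and $n_{0,\beta}(c_2)$ for the pairing with $c_2(X)$. The \emph{meeting numbers} $m_{\beta_1,\beta_2}$ vanish unless $\beta_1,\beta_2\in A_+$, and are then given by the recursion
\begin{equation}\label{eq:meeting}
\begin{aligned}
m_{\beta_1,\beta_2}&=n_{0,\beta_1}\cdot n_{0,\beta_2}+m_{\beta_1,\beta_2-\beta_1}+m_{\beta_1-\beta_2,\beta_2}\qquad(\beta_1\neq\beta_2),\\
m_{\beta,\beta}&=n_{0,\beta}(c_2)+n_{0,\beta}\cdot n_{0,\beta}-\sum_{\beta_1+\beta_2=\beta}m_{\beta_1,\beta_2}.
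\end{aligned}
\end{equation}
Finally, with $\sigma(d)$ the sum of the divisors of $d$, rational numbers $n_{1,\beta}$ are defined by
\begin{equation}\label{eq:KP}
\begin{aligned}
\sum_\beta N_{1,\beta}q^\beta={}&\sum_\beta n_{1,\beta}\sum_{d\geq1}\frac{\sigma(d)}{d}q^{d\beta}
+\frac1{24}\sum_\beta n_{0,\beta}(c_2)\log(1-q^\beta)\\
&-\frac1{24}\sum_{\beta_1,\beta_2}m_{\beta_1,\beta_2}\log(1-q^{\beta_1+\beta_2}).
\end{aligned}
\end{equation}
They are meant to count elliptic curves in $X$. Our main result confirms Conjecture~1 of \cite{KP}.

\begin{thma}\label{thm:A}
Let $X$ be a smooth complex projective fourfold with trivial canonical bundle. Then $n_{1,\beta}\in\Z$ for every $\beta\in A_+$.
\end{thma}

The numbers $N_{1,\beta}$ are defined for Calabi--Yau varieties of any dimension. Part of the argument applies to all of them.

\begin{thma}\label{thm:B}
Let $X$ be a smooth complex projective variety of dimension $n\geq3$ with trivial canonical bundle. Then the series $\exp\big(24\sum_{\beta\in A_+}N_{1,\beta}q^\beta\big)$ has integer coefficients.
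\end{thma}

Here is some background. For threefolds, the integrality predicted by Gopakumar and Vafa was proved in all genera by Ionel--Parker \cite{IP}, and the accompanying finiteness statement by Doan--Ionel--Walpuski \cite{DIW}. Ionel--Parker also treated genus zero in higher dimensions. For fourfolds their theorem \cite[Theorem 9.2]{IP} is Conjecture~0 of \cite{KP}. We will use it in the following form:
\begin{equation}\label{eq:IP}
\text{if $X$ is projective, then $n_{0,\beta}$ lies in the image of $H_4(X;\Z)$.}
\end{equation}
Genus one is harder because the rational curves of a fourfold move in families and meet one another, and elliptic curves cover these families. The evidence for Theorem~\ref{thm:A} has come from computations in examples \cite{KP}, and from the conjectural sheaf-theoretic descriptions of Cao--Maulik--Toda \cite{CMT} and Cao--Toda \cite{CT}. Pandharipande--Zinger \cite{PZ} stated an analogous conjecture for fivefolds. To our knowledge, no general integrality theorem in genus one was previously available in dimension greater than three.

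\subsection{Proof strategy}

We need to allow some noncompact targets. A \textbf{Calabi--Yau pair} $(X,A)$ consists of a smooth quasi-projective variety $X$ with trivial canonical bundle and a monoid $A\subset H_2(X;\Z)$ of effective curve classes. We require that $A$ contains all effective summands of its elements, and that $\Mbar_{g,0}(X,\beta)$ is proper for $g\leq1$ and $\beta\in A_+$. In dimension four, the definitions \eqref{eq:AM}--\eqref{eq:KP} make sense for every such pair.

A sequence $u=(u_k)_{k\geq1}$ of rational numbers acts on functions on $A_+$ by
\[
(u*F)(\beta)=\sum_{k\gamma=\beta}u_kF(\gamma).
\]
Composition of these operators is Dirichlet convolution of sequences. In particular, an integer sequence with $u_1=1$ has an integer inverse. We write $N_1$ and $n_1$ for the functions $\beta\mapsto N_{1,\beta}$ and $\beta\mapsto n_{1,\beta}$.

\begin{defn}
A \textbf{quadratic expression} $Q$ is a collection of rational numbers $a_k$ and $C_{k,l}=C_{l,k}$, where $k,l\geq1$. On each four-dimensional Calabi--Yau pair it defines the function
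\begin{equation}\label{eq:Q}
Q(\beta)=\sum_{k\gamma=\beta}a_k\,n_{0,\gamma}(c_2)+\frac12\sum_{k\gamma+l\delta=\beta}C_{k,l}\;n_{0,\gamma}\cdot n_{0,\delta}.
\end{equation}
The sums run over $k,l\geq1$ and $\gamma,\delta\in A_+$, and the second sum is over ordered tuples.
\end{defn}

The coefficients are not allowed to depend on $X$. If $Q$ is a quadratic expression, then so is $u*Q$. Replacing $n_0$ by $N_0$ in \eqref{eq:Q} gives, by \eqref{eq:AM}, a quadratic expression with the same coefficient $a_1$.

The perturbation method of Bai--Xu attaches an integer $I_g(\beta)$ to $\Mbar_{g,0}(X,\beta)$ for $g=0,1$ (see Section~\ref{sec:FOP}). The first step is to compare these integers with Gromov--Witten invariants.

\begin{thma}\label{thm:C}
There exist a sequence $b$ with $b_1=1$ and quadratic expressions $Q_0,Q_1$ such that on every four-dimensional Calabi--Yau pair
\[
I_1=b*N_1+Q_1,\qquad I_0=Q_0 .
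\]
The coefficient $a_1$ of $Q_0$ is $-\frac12$.
\end{thma}

We do not compute the other coefficients. Instead, we test the formula on two local models, described in Section~\ref{sec:models}. The \emph{elliptic model} is a vector bundle over an elliptic curve. The \emph{$A_2$ model} is a bundle of resolved $A_2$ singularities over a surface. The second model detects all the denominators that a quadratic expression can have.

\begin{thma}\label{thm:D}
A quadratic expression that takes integer values on the $A_2$ model takes integer values on every smooth projective fourfold with trivial canonical bundle.
\end{thma}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $s_d=\sigma(d)/d$. By Lemma~\ref{lem:meeting}, the difference $N_1-s*n_1$ is a quadratic expression. Hence, by Theorem~\ref{thm:C}, so is $I_1-u*n_1$, where $u=b*s$. Note that $u_1=1$.

The elliptic model has $A=\N$ and contains no rational curves. On it, $n_{1,1}=1$ and $n_{1,d}=0$ for $d>1$ (Proposition~\ref{prop:elliptic}). Thus $u_d=I_1(d)$ is an integer, and $u$ has an integer inverse. We obtain a quadratic expression $Q$ such that
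\[
n_1+Q=u^{-1}*I_1
\]
is integer valued on every four-dimensional Calabi--Yau pair. On the $A_2$ model $n_1=0$ (Corollary~\ref{cor:A2}), so $Q$ is integer valued there. By Theorem~\ref{thm:D}, $Q$ is integer valued on $X$. Therefore so is $n_1$.
\end{proof}

\subsection{Fukaya--Ono--Parker perturbations}

In their proof of the Arnold conjecture over the integers, Bai and Xu \cite{BXA} used the fact that moduli spaces of holomorphic curves are complex in the directions normal to their isotropy strata. Following Fukaya--Ono \cite{FO} and B.~Parker \cite{Par}, they perturb the defining section by a single-valued section that is modelled on complex polynomials in these directions. The zeros with trivial isotropy then form a cycle with integer coefficients \cite{BXA,BXT}. We call these \emph{FOP perturbations}.

The resulting count differs from the rational one by contributions of curves with automorphisms. In Section~\ref{sec:FOP} we show that the difference is a universal combination of characteristic numbers of fixed loci. A stable map fixed by a finite group factors through the quotient curve, so each such number can be pushed forward to a moduli space of quotient maps. The class to be integrated there depends only on the domain curve, the classes of its components, and the pullback of $T_X$. The stack of such data has very little cohomology in degrees zero and two, and this yields Theorem~\ref{thm:C}.

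\subsection{Discussions}

\subsubsection{Related methods}
A relation between Fukaya--Ono counts and Gopakumar--Vafa invariants was suggested by Joyce \cite{Joy}; see also the introduction of \cite{BXT}. The closest earlier argument we know is that of Chou--Lee \cite{CL}. They deduce genus zero integrality from quantum $K$-theory, using the description of symmetric stable maps by Givental--Tonita \cite{GT}. Yan \cite{Yan} applies $K(n)$-local invariants to Gopakumar--Vafa theory.

The only property of the FOP count that we use is Theorem~\ref{thm:fixed}. The holomorphic Euler characteristic of the virtual structure sheaf satisfies a formula of the same shape \cite{Ton}, and could be used in its place.

\subsubsection{A parity theorem}
Along the way we prove that $n_{0,\beta}(c_2)$ is always even (Proposition~\ref{prop:even}). This is the role of the genus zero count $I_0$. Without it, the argument would give only $2n_{1,\beta}\in\Z$.

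\subsubsection{Remaining questions}
We use algebraic virtual classes, and make no claim about symplectic manifolds that are not projective. Theorem~\ref{thm:B} bounds denominators in dimension five, but does not prove the conjecture of \cite{PZ}.

\subsection{Outline}
\begin{itemize}
\item Section~\ref{sec:FOP} recalls the integer counts and proves the fixed point formula.
\item Section~\ref{sec:models} computes the invariants of the two models.
\item Section~\ref{sec:arith} solves the recursion \eqref{eq:meeting} and proves Theorem~\ref{thm:D}.
\item Section~\ref{sec:sym} studies symmetric stable maps and proves Theorem~\ref{thm:C}.
\item Section~\ref{sec:higher} proves Theorem~\ref{thm:B}.
\item Appendix~\ref{app} passes from obstruction theories to derived orbifold charts.
\end{itemize}
Homology and cohomology have rational coefficients unless others are indicated, and $\N$ includes $0$.

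\section{Recap of the FOP count and a fixed point formula}\label{sec:FOP}

\subsection{Derived orbifolds and integer counts}

A compact \textbf{derived orbifold} $\mc D=(\mc U,\mc E,\mc S)$ consists of an orbifold $\mc U$, a vector bundle $\mc E\to\mc U$, and a continuous section $\mc S$ with compact zero set. All our derived orbifolds are stably complex: $\mc E$ is a complex bundle, and so is the sum of $T\mc U$ with a trivial real bundle.

Let $\Oder_*$ be their bordism group, graded by virtual real dimension (see \cite{P2} and \cite[Section 2.2]{BXA}). Besides bordism, the relations allow us to shrink $\mc U$ around the zero set and to stabilize by a complex vector bundle. Each $\mc D$ has a rational virtual class $[\mc D]^\vir$, the localized Euler class of $\mc S$. Closed stably complex manifolds give a homomorphism $\Omega^U_*\to\Oder_*$.

\begin{thm}\label{thm:FOP}\hfill
\begin{enumerate}
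\item {\rm (Bai--Xu \cite{BXT}, \cite[Section 2]{BXA})} The signed number of isotropy-free zeros of a strongly transverse FOP perturbation defines a homomorphism $\Oder_0\to\Z$. It sends a point to $1$.
\item {\rm (Abouzaid--Bai \cite{AB})} The homomorphism $\Omega^U_*\to\Oder_*$ has a left inverse.
\end{enumerate}
\end{thm}

The left inverse is constructed by resolving the singularities of the FOP zero locus. For $d=0,1$ we define
\[
I:\Oder_{2d}\to\Z
\]
as the count in (1) if $d=0$, and as the left inverse in (2) followed by the Todd genus if $d=1$.

\subsection{Characteristic numbers}

For a finite group $G$, let $\mc U^G$ be the orbifold of pairs consisting of a point $x\in\mc U$ and an injective homomorphism $G\to\Aut(x)$. Bundles pulled back from $\mc U$ to $\mc U^G$ carry a fibrewise $G$-action. The section $\mc S$ pulls back to a section of the invariant part $\mc E^G$. This defines a compact stably complex derived orbifold $\mc D^G$.

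For each irreducible complex representation $\rho$ of $G$, there is a virtual complex bundle $T_\rho={\rm Hom}_G(\rho,T\mc U-\mc E)$ on $\mc U^G$. Let $\mc D^{G,\tau}$ be the open and closed part on which these bundles have ranks $\tau=(\tau_\rho)$. The \textbf{characteristic numbers} of $\mc D$ are the integrals over $[\mc D^{G,\tau}]^\vir$ of the monomials in the classes $\ch_j(T_\rho)$, $j\geq1$. Here $G$ runs over isomorphism classes of finite groups.

The construction $\mc D\mapsto\mc D^G$ respects bordism, shrinking and stabilization. Hence the characteristic numbers are homomorphisms on $\Oder_{2d}$. Only finitely many are nonzero on a given $\mc D$.

\begin{prop}\label{prop:detect}
If all characteristic numbers of $\mc D$ vanish, then $\mc D$ has finite order in $\Oder_{2d}$.
\end{prop}

\begin{thm}\label{thm:fixed}
For $d=0,1$ there are polynomials $P_{G,\tau}$ with rational coefficients such that every $\mc D\in\Oder_{2d}$ satisfies
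\begin{equation}\label{eq:fixed}
I(\mc D)=\sum_{G,\tau}\int_{[\mc D^{G,\tau}]^\vir}P_{G,\tau}\big(\ch_j(T_\rho)\big).
\end{equation}
For the trivial group, the integrand is $1$ if $d=0$ and $\frac12c_1(T\mc U-\mc E)$ if $d=1$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:detect}, the characteristic numbers embed $\Oder_{2d}\otimes\Q$ in a direct sum of copies of $\Q$. There are finitely many copies for each $(G,\tau)$, indexed by the monomials of the appropriate degree. Extending $I$ to a linear functional on the direct sum gives \eqref{eq:fixed}. Evaluating on a point and on $\PP^1$ gives the last assertion.
\end{proof}

\subsection{Proof of Proposition \ref{prop:detect}}

The argument is the induction on isotropy of Conner--Floyd \cite{CF}. We use the following theorem of Pardon \cite{P1}. A finite-dimensional orbispace with isotropy groups of bounded order carries a complex vector bundle whose fibres are nonzero multiples of the regular representations of the isotropy groups.

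Let $G$ be an isotropy group of maximal order on $\mc S^{-1}(0)$, possibly trivial. We will show that a positive multiple of $\mc D$ is bordant to a derived orbifold in which $G$ does not occur, and in which any new isotropy groups are proper subgroups of $G$. After finitely many such steps the zero set is empty.

\smallskip
\noindent\emph{Step 1: the deepest stratum bounds.}
Shrink $\mc U$ so that no isotropy group has order greater than $|G|$. The points with isotropy isomorphic to $G$ then form a closed suborbifold $\mc U_G$, which is a $G$-gerbe over a manifold. Along $\mc U_G$, split $\mc E=\mc E'\oplus\mc E''$ into its invariant part and the complementary isotypic summands.

The section $\mc S|_{\mc U_G}$ takes values in $\mc E'$, which is an ordinary vector bundle on the underlying manifold. After a small perturbation we may therefore assume that $\mc S|_{\mc U_G}$ is transverse to zero. Its zero set $F$ is a $G$-gerbe over a closed stably complex manifold $|F|$. Let $\mc N$ be the normal bundle of $\mc U_G$, and put $\nu=(\mc N-\mc E'')|_F$.

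A $G$-gerbe with a virtual complex bundle having no invariant part is classified by a map to a space $\mc K_G$. This space fibres over $B\Aut(BG)$ with fibre $\prod_{\rho\neq1}(\Z\times BU)$. The only nonzero homotopy groups of the base are the finite groups $\pi_1={\rm Out}(G)$ and $\pi_2=Z(G)$. Hence the ${\rm Out}(G)$-cover of $\mc K_G$ has the rational homology of the fibre.

It follows that the class of $(F,\nu)$ in $\Omega^U_*(\mc K_G)\otimes\Q$ is determined by the Chern numbers, including those of the tangent bundle, on the induced ${\rm Out}(G)$-cover of $|F|$. That cover is the coarse space of the zero set of $\mc D^G$. So these numbers are $|Z(G)|$ times the characteristic numbers of $\mc D$, and they vanish. Replacing $\mc D$ by a multiple, we may assume that $F=\partial W$, where $W$ is a $G$-gerbe over a compact stably complex manifold, and that $\nu$ extends over $W$.

\smallskip
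\noindent\emph{Step 2: extending the bundles.}
Pardon's theorem gives a bundle $R$ on $\mc U\cup_FW$. The bundle $\mc E$ embeds in a sum of copies of $R|_{\mc U}$. After stabilizing by the complement, $\mc E|_F$ extends over $W$. Then $\mc N|_F=\nu+\mc E''|_F$ extends as a virtual bundle. Stabilizing by further copies of $R$ makes all multiplicities large compared with $\dim W$. Thus $\mc N|_F$ extends to a complex bundle on $W$ with no invariant part. We use the same letters for the extensions.

\smallskip
\noindent\emph{Step 3: surgery.}
Remove from $\mc U$ the part of $\mc U_G$ outside an open tubular neighborhood of $F$ in $\mc U_G$. This is a closed set containing no zeros. Now $\mc U_G$ is the total space of $\mc E'|_F$, and it has a closed tubular neighborhood $D(\mc N)\times_F\mc E'$ on which $\mc E$ is pulled back from $F$. If this neighborhood is thin enough, we can deform $\mc S$, keeping the zero set compact, so that its $\mc E'$-component there is the projection.

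Attach $D(\mc N)\times_W\mc E'$ to $\mc U\times[0,1]$ along this neighborhood in $\mc U\times\{1\}$, and smooth the corners. Extend the $\mc E'$-component of the section by the projection, and the $\mc E''$-component arbitrarily. The new zeros lie in the compact disc bundle $D(\mc N)\to W$. The stable complex structure extends, because the tangent bundle of the attached piece is $TW\oplus\mc N\oplus\mc E'$.

We have built a bordism. At its other end, the tubular neighborhood has been replaced by $S(\mc N)\times_W\mc E'$. Since $\mc N$ has no invariant vectors, all isotropy groups on this piece are proper subgroups of $G$. \qed

\subsection{Moduli spaces of stable maps}

Let $(X,A)$ be a Calabi--Yau pair and let $M=\Mbar_{g,0}(X,\beta)$, with $g\leq1$ and $\beta\in A_+$. Let $M^G$ be the stack of stable maps with an injective homomorphism from $G$ to their automorphism group. The invariant part of the obstruction theory of $M$ is a perfect obstruction theory for $M^G$. This is proved as in \cite[Proposition 1]{GP}, since taking invariants is exact.

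\begin{prop}\label{prop:chart}
There is a compact stably complex derived orbifold $\mc D$ with zero set $M$, such that $T\mc U-\mc E$ restricts to the virtual tangent bundle of $M$, and $[\mc D^G]^\vir$ is the homology class of $[M^G]^\vir$ for every finite group $G$.
\end{prop}

The proof is in Appendix~\ref{app}. By Theorem~\ref{thm:fixed}, the number $I(\mc D)$ does not depend on the choice of $\mc D$. We denote it by $I_g(\beta)$. Thus $I_1$ is defined in every dimension, and $I_0$ is defined for fourfolds.

\section{Two local models}\label{sec:models}

\subsection{The elliptic model}

Let $E$ be an elliptic curve and let $n\geq3$. Choose non-torsion line bundles $L_1,\dots,L_{n-1}$ of degree zero on $E$ whose product is trivial. The \textbf{elliptic model} of dimension $n$ is the total space of $\bigoplus L_i$. Its only complete curve is the zero section, so $A=\N$.

\begin{prop}\label{prop:elliptic}
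The elliptic model contains no rational curves. The stack $\Mbar_{1,0}(X,d)$ is finite, reduced and unobstructed, and $N_{1,d}=\sigma(d)/d$. For $d=1$ it is a point with trivial automorphism group.
\end{prop}

\begin{proof}
A stable map of genus one and degree $d$ is a connected \'etale cover of $E$. There are $\sigma(d)$ such covers, each with $d$ automorphisms. The pullback of $L_i$ is nontrivial of degree zero, so it has no cohomology.
\end{proof}

\subsection{The $A_2$ model}

Let $\mf h=\{t\in\C^3: t_1+t_2+t_3=0\}$, and let $\mc X\to\mf h$ be the simultaneous resolution of the family
\[
xy=(z-t_1)(z-t_2)(z-t_3).
\]
Let $\C^*$ act with weights $1,2,1,1$ on $x,y,z,t$. The central fibre $S$ is the minimal resolution of the $A_2$ singularity. Its two exceptional curves have classes $\alpha_1,\alpha_2$, with $\alpha_i^2=-2$ and $\alpha_1\cdot\alpha_2=1$. We call $\alpha_1$, $\alpha_2$ and $\theta=\alpha_1+\alpha_2$ the \emph{roots}.

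The roots correspond to the three lines $t_i=t_j$ in $\mf h$. A fibre away from these lines has no complete curves. A fibre over a nonzero point of one of them has a single complete curve, in the class of the corresponding root.

Let $B$ be a smooth projective variety, $L$ a line bundle on $B$, and $t$ a section of $L\otimes\mf h$. Twisting $\mc X$ by $L$ and pulling back along $t$ gives a smooth family of surfaces $X(B,L,t)\to B$. It is a crepant resolution of a hypersurface in the total space of $L\oplus L^2\oplus L$, cut out by a section of $L^3$. So its canonical bundle is pulled back from $K_B\otimes L^{-1}$. When $t=0$, the exceptional curves sweep out divisors $E_{\alpha_1}$ and $E_{\alpha_2}$. Put $E_\theta=E_{\alpha_1}+E_{\alpha_2}$.

The \textbf{$A_2$ model} is $X(B,K_B,0)$, where $B$ is the blowup of $\PP^2$ at eight points, so that $K_B^2=1$. Its monoid $A=\N\alpha_1+\N\alpha_2$ consists of the classes of curves in the fibres.

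\begin{prop}\label{prop:A2}
On the $A_2$ model the following hold.
\begin{enumerate}
\item The class $n_{0,\beta}$ vanishes unless $\beta$ is a root. For roots $\alpha,\alpha'$ we have $n_{0,\alpha}\cdot n_{0,\alpha'}=\alpha\cdot\alpha'$.
\item $n_{0,\alpha_1}(c_2)=n_{0,\alpha_2}(c_2)=2$ and $n_{0,\theta}(c_2)=4$.
\item $N_{1,d\alpha}=-\frac1{12d}$ for each root $\alpha$ and each $d\geq1$. All other $N_{1,\beta}$ vanish.
\end{enumerate}
\end{prop}

\begin{proof}
This is a form of the known Gromov--Witten theory of $A_2$ \cite{Mau}. We derive it by the deformation argument of Bryan--Katz--Leung \cite{BKL}.

First let $B$ and $L$ be arbitrary, let $t=0$, and put $\ell=c_1(L)$. The moduli spaces of $X(B,L,0)$ in fibre classes are bundles over $B$. Their fibrewise virtual classes are induced by the $\C^*$-equivariant virtual classes for $S$. In genus zero, the absolute virtual class equals the fibrewise one. In genus one, it is the fibrewise class capped with the Euler class of $\lambda^\vee\otimes T_B$, where $\lambda$ is the Hodge line bundle.

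Both $\Mbar_{1,0}(S,\beta)$ and $\Mbar_{0,1}(S,\beta)$ are proper of virtual dimension zero. The equivariant homology of the exceptional locus of $S$ is free on the classes of a fixed point and of the two curves. Hence there are rational numbers $x_\beta,y_\beta,z_\beta,w_{\beta,1},w_{\beta,2}$, independent of $B$ and $L$, with the following properties. The fibrewise genus one class pushes forward to $x_\beta[B]$, and its product with $c_1(\lambda)$ pushes forward to $y_\beta\,\ell\cap[B]$. In genus zero,
\[
\ev_*[\Mbar_{0,1}]^\vir=z_\beta[B]+\ell\cap\big(w_{\beta,1}[E_{\alpha_1}]+w_{\beta,2}[E_{\alpha_2}]\big),
\]
where $B$ is embedded by the fixed point.

We determine the constants by deforming $t$. The moduli spaces are proper over the parameter space, because the exceptional locus of $\mc X$ is proper over $\mf h$. If $B$ is a point, a generic $t$ leaves no curves. So $x_\beta=z_\beta=0$.

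Next let $B$ be a curve of genus two and let $L=K_B$. For generic $t$, each $t_i-t_j$ has two simple zeros, and the six zeros are distinct. The complete curves in the fibres of $X(B,K_B,t)$ are then six disjoint rational curves with normal bundle $\mc O(-1)^{\oplus2}$, two for each root. In degree $d$ such a curve contributes $1/d^3$ in genus zero \cite{Voi} and $1/(12d)$ in genus one \cite{GP}. Comparing with $t=0$, where the genus one invariant is $-2y_\beta$, we find
\[
w_{d\alpha,1}\,\alpha_1+w_{d\alpha,2}\,\alpha_2=\frac{\alpha}{d^2},\qquad y_{d\alpha}=-\frac1{12d}.
\]
All constants vanish if $\beta$ is not a multiple of a root.

Now let $B$ be the surface with $K_B^2=1$. We have shown that $n_{0,\alpha}=K_B\cap[E_\alpha]$ for each root and that the other $n_{0,\beta}$ vanish. This gives (1). Since $c_1(\lambda)^2=0$, the Euler class of $\lambda^\vee\otimes T_B$ is $c_2(B)+c_1(\lambda)K_B$. Hence $N_{1,\beta}=y_\beta$, which gives (3).

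For (2), let $v$ be the first Chern class of the vertical tangent bundle of the $\PP^1$-bundle $E_{\alpha_i}\to B$. The normal bundle of $E_{\alpha_i}$ has first Chern class $K_B-v$. Therefore
\[
c_2(X)|_{E_{\alpha_i}}=c_2(B)-K_B^2+v(K_B-v).
\]
The classes $v$ and $v^2$ push forward to $2$ and $0$ on $B$. Multiplying by $K_B$ and integrating gives $2K_B^2=2$.
\end{proof}

\section{Proof of the Klemm--Pandharipande conjecture}\label{sec:arith}

This section supplies the algebraic statements used in the proof of Theorem~\ref{thm:A}. We assume Theorem~\ref{thm:C}, whose proof in Section~\ref{sec:sym} is independent of them.

\subsection{The meeting numbers}

Put
\[
e(\beta)=n_{0,\beta}(c_2)-\sum_{\beta_1+\beta_2=\beta}m_{\beta_1,\beta_2}.
\]
With $s_d=\sigma(d)/d$ and $r_d=1/d$, the definition \eqref{eq:KP} reads
\begin{equation}\label{eq:KP2}
N_1=s*n_1-\tfrac1{24}\,r*e .
\end{equation}

\begin{lemma}\label{lem:meeting}
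Let $\varphi$ be Euler's totient function. Then
\begin{equation}\label{eq:e}
(\varphi*e)(\beta)=n_{0,\beta}(c_2)-\sum_{\substack{k\gamma+l\delta=\beta\\ \gcd(k,l)=1}}n_{0,\gamma}\cdot n_{0,\delta}.
\end{equation}
In particular, $e$ and $N_1-s*n_1$ are quadratic expressions.
\end{lemma}

\begin{proof}
For $\gamma,\delta\in A_+$, let $w(\gamma,\delta)=n_{0,\gamma}\cdot n_{0,\delta}$ if $\gamma\neq\delta$, and let $w(\gamma,\gamma)=n_{0,\gamma}\cdot n_{0,\gamma}+e(\gamma)$. The two rules \eqref{eq:meeting} combine into
\[
m_{\beta_1,\beta_2}=w(\beta_1,\beta_2)+m_{\beta_1,\beta_2-\beta_1}+m_{\beta_1-\beta_2,\beta_2}\qquad(\beta_1,\beta_2\in A_+).
\]
Iterating, we see that $m_{\beta_1,\beta_2}$ is the sum of $w(\gamma,\delta)$ over all words $T$ in the matrices
$\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$
and all $\gamma,\delta\in A_+$ with $T\binom{\gamma}{\delta}=\binom{\beta_1}{\beta_2}$. By Euclid's algorithm, $T\mapsto(1,1)T$ is a bijection from words to pairs of coprime positive integers. Hence
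\[
\sum_{\beta_1+\beta_2=\beta}m_{\beta_1,\beta_2}
=\sum_{\substack{k\gamma+l\delta=\beta\\ \gcd(k,l)=1}}n_{0,\gamma}\cdot n_{0,\delta}
+\sum_{\substack{d\gamma=\beta\\ d\geq2}}\varphi(d)\,e(\gamma).
\]
The left side equals $n_{0,\beta}(c_2)-e(\beta)$, and \eqref{eq:e} follows.
\end{proof}

\begin{cor}\label{cor:A2}
On the $A_2$ model, $n_1=0$.
\end{cor}

\begin{proof}
We evaluate the sum in \eqref{eq:e} at $\beta=i\alpha_1+j\alpha_2$, using Proposition~\ref{prop:A2} and $\alpha_1\cdot\theta=\alpha_2\cdot\theta=-1$.

The terms with $\gamma=\delta$ contribute $-2\varphi(d)$ when $\beta$ is $d$ times a root and $d\geq2$. Terms with $\gamma\neq\delta$ occur only when $i,j$ are positive and coprime. In that case the pair $\{\alpha_1,\alpha_2\}$ contributes $2$. The pair $\{\alpha_1,\theta\}$ contributes $-2$ if $i>j$, and $\{\alpha_2,\theta\}$ contributes $-2$ if $j>i$. These contributions cancel unless $\beta=\theta$.

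So the right side of \eqref{eq:e} is $2\varphi(d)$ if $\beta$ is $d$ times a root, with $d\geq1$, and is zero otherwise. Thus $e$ equals $2$ on the roots and vanishes elsewhere. By Proposition~\ref{prop:A2}(3), $N_1=-\frac1{24}r*e$. Now \eqref{eq:KP2} gives $n_1=0$.
\end{proof}

\subsection{Denominators of quadratic expressions}

\begin{lemma}\label{lem:denominators}
If $Q$ is integer valued on the $A_2$ model, then $C_{k,l}\in\Z$ and $2a_k\in\Z$ for all $k,l$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:A2},
\begin{align*}
Q(i\alpha_1+j\alpha_2)&=C_{i,j}-C_{i-j,j}\qquad(i>j\geq1),\\
Q(d\alpha_1)&=2a_d-\sum_{k+l=d}C_{k,l},\\
Q(d\theta)&=4a_d-\sum_{k+l=d}C_{k,l}+C_{d,d}.
\end{align*}
The last two lines give $Q(d\theta)-2Q(d\alpha_1)=C_{d,d}+\sum_{k+l=d}C_{k,l}$. Together with the first line and symmetry, this proves $C_{k,l}\in\Z$ by induction on $k+l$. The second line then gives $2a_d\in\Z$.
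\end{proof}

Let $X$ be projective. By \eqref{eq:IP}, all the numbers $n_{0,\gamma}\cdot n_{0,\delta}$ and $n_{0,\gamma}(c_2)$ are integers. Since $c_1(X)=0$, the fourth Wu class of $X$ is the reduction of $c_2(X)$. Therefore
\[
n_{0,\gamma}\cdot n_{0,\gamma}\equiv n_{0,\gamma}(c_2)\pmod 2 .
\]
In the second sum of \eqref{eq:Q}, the terms with $(k,\gamma)\neq(l,\delta)$ come in equal pairs. Hence every $Q$ as in Lemma~\ref{lem:denominators} satisfies
\begin{equation}\label{eq:modZ}
Q(\beta)\equiv\sum_{k\gamma=\beta}2a_k\,\frac{n_{0,\gamma}(c_2)}2+\sum_{2k\gamma=\beta}C_{k,k}\,\frac{n_{0,\gamma}(c_2)}2\pmod\Z ,
\end{equation}
where the coefficients $2a_k$ and $C_{k,k}$ are integers.

\begin{prop}\label{prop:even}
On a smooth projective fourfold with trivial canonical bundle, $n_{0,\beta}(c_2)$ is even for every $\beta\in A_+$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:C}, $Q_0=I_0$ is integer valued on every four-dimensional Calabi--Yau pair. So \eqref{eq:modZ} applies to $Q_0$, and its left side is an integer. The term $k=1$ of the first sum is $-\frac12n_{0,\beta}(c_2)$. Every other term involves a class $\gamma$ of smaller degree with respect to an ample divisor. The claim follows by induction on the degree.
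\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Combine \eqref{eq:modZ} with Proposition~\ref{prop:even}.
\end{proof}

\section{Symmetric stable maps}\label{sec:sym}

Let $(X,A)$ be a Calabi--Yau pair of dimension $n$, and fix a trivialization of its canonical bundle. We express the fixed loci $M^G$ in terms of Artin stacks that depend only on the monoid $A$ and on $n$.

\subsection{Labelled curves}

Let $\mf M_h$ be the smooth Artin stack of prestable curves of genus $h$. Call a component of a prestable curve \emph{stable} if its normalization, marked by the preimages of the nodes, is a stable pointed curve.

For $h\leq1$ and $\gamma\in A_+$, let $\mf M_{h,\gamma}$ be Costello's stack of labelled curves \cite[Section 2]{Cos}. Its objects are prestable curves $D$ of genus $h$ with an element of $A$ attached to each irreducible component. The labels have sum $\gamma$, they add when nodes are smoothed, and the components labelled $0$ are stable. This stack is of finite type and \'etale over $\mf M_h$.

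Let $\mf B_{h,\gamma}\to\mf M_{h,\gamma}$ be the smooth morphism whose fibre over $D$ is the stack of rank $n$ bundles $V$ on $D$ with trivialized determinant. A stable map $f:D\to X$ gives labels and the bundle $V=f^*T_X$. This defines a morphism
\[
\Mbar_{h,0}(X,\gamma)\to\mf B_{h,\gamma}.
\]

On $\mf B_{0,\gamma}$ we have the class $\kappa=\pi_*c_2(V)$, where $\pi$ is the universal curve. For each unordered decomposition $\gamma=\gamma_1+\gamma_2$ in $A_+$, we also have the divisor $\Delta_{\gamma_1,\gamma_2}$ of curves with a node separating these two labels.

\begin{lemma}\label{lem:cohomology}
The stack $\mf B_{1,\gamma}$ is connected. For $n=4$, the group $H^2(\mf B_{0,\gamma})$ is spanned by $\kappa$ and the classes $\Delta_{\gamma_1,\gamma_2}$, and $\kappa$ is nonzero on the locus of smooth curves.
\end{lemma}

\begin{proof}
Both stacks are smooth, and smooth curves are dense in them. The stack of $SL_n$-bundles on a smooth curve $D$ has the homotopy type of ${\rm Map}(D,BSU(n))$ \cite{AtB}, which is connected. This proves the first claim.

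In genus zero, the locus of smooth curves fibres over $BPGL_2$ with fibre ${\rm Map}(S^2,BSU(4))$. This fibre is simply connected, and its $H^2$ is one-dimensional and generated by $\kappa$. Since $H^2(BPGL_2)=0$, the class $\kappa$ is a basis for $H^2$ of the locus of smooth curves.

The complement of this locus is the union of the divisors $\Delta_{\gamma_1,\gamma_2}$. Each is irreducible, because the stack of $SL_4$-bundles on two lines meeting at a point is smooth and connected. The localization sequence completes the proof.
\end{proof}

For $n=4$, the forgetful and splitting axioms for virtual classes \cite{Beh} give
\begin{equation}\label{eq:integrals}
\int_{[\Mbar_{0,0}(X,\gamma)]^\vir}\kappa=N_{0,\gamma}(c_2),\qquad
\int_{[\Mbar_{0,0}(X,\gamma)]^\vir}\Delta_{\gamma_1,\gamma_2}=\frac{N_{0,\gamma_1}\cdot N_{0,\gamma_2}}{\epsilon},
\end{equation}
where $\epsilon=2$ if $\gamma_1=\gamma_2$ and $\epsilon=1$ otherwise.

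\subsection{Curves with a group action}

Fix $g\leq1$ and a finite group $G$. Let $\mf M_g^G$ be the stack of prestable curves $C$ of genus $g$ with a faithful $G$-action. We allow elements of $G$ to act trivially on some components, and impose no condition at the nodes. This stack is smooth, and its tangent complex is the invariant part of that of $\mf M_g$. The quotient $C/G$ is a prestable curve of genus $h\leq g$. Since we work in characteristic zero, its formation preserves flatness and commutes with base change.

Let $\mf P^G_{h,\gamma,\beta}$ be the stack of $C\in\mf M^G_g$ with $C/G$ of genus $h$, together with labels $\gamma_v\in A$ on the components of $C/G$, subject to two conditions.
\begin{enumerate}
\item Every component of $C$ lying over a component labelled $0$ is stable.
\item $\sum_v\gamma_v=\gamma$ and $\sum_vd_v\gamma_v=\beta$, where $d_v$ is the degree of $C\to C/G$ over the component $v$.
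\end{enumerate}
It is \'etale over $\mf M_g^G$, and hence smooth. Successively contracting the unstable components of $C/G$ labelled $0$ produces a curve $D\in\mf M_{h,\gamma}$ and a $G$-invariant map $\phi:C\to D$. We obtain a morphism
\[
p:\mf P^G_{h,\gamma,\beta}\to\mf M_{h,\gamma}.
\]

\begin{lemma}\label{lem:proper}\hfill
\begin{enumerate}
\item The morphism $p$ is proper and of Deligne--Mumford type. For fixed $\gamma,\beta$, its source is empty for all but finitely many $G$.
\item Let $\iota:A'\to A$ be a homomorphism with $\iota^{-1}(0)=\{0\}$, where $A'=\N$ or $\N^2$, and let $\iota(\gamma')=\gamma$. The base change of $\mf P^G_{h,\gamma,\beta}$ along the \'etale morphism $\mf M_{h,\gamma'}\to\mf M_{h,\gamma}$ is the disjoint union of the stacks $\mf P^G_{h,\gamma',\beta'}$ with $\iota(\beta')=\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that the fibre of $p$ over a labelled curve $D$ parametrizes the following data: a stable map $\phi:C\to D$ of genus $g$ and an embedding $G\subset\Aut(\phi)$, such that the stabilization of the map $C/G\to D$ is an isomorphism, and the labels of $D$ weighted by the degrees of $\phi$ have sum $\beta$.

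An object of $\mf P^G_{h,\gamma,\beta}$ gives such data, since the components contracted by $\phi$ are stable by condition (1). Conversely, given such data, label the components of $C/G$ by the labels of their images, with $0$ on the contracted ones. We must check condition (1). A component of $C$ contracted by $\phi$ is stable because $\phi$ is. Any other component over a label $0$ is a finite cover of a stable component of $D$. All its points over nodes of $D$ are nodes of $C$, so it is stable by the Riemann--Hurwitz formula. These constructions are mutually inverse and work in families, which proves the claim.

Part (2) follows, because the labels enter this description only through the condition on degrees.

For part (1), consider a family $D\to Y$, which we may assume projective after an \'etale base change. The $G$-fixed stack of $\Mbar_{g,0}(D/Y)$, in degrees at most $|G|$, is a proper Deligne--Mumford stack over $Y$. On the open and closed part where the quotient has genus $h$, taking the quotient and stabilizing defines a morphism to $\Mbar_{h,0}(D/Y)$. Our stack is an open and closed part of the preimage of the section given by the identity of $D$. This section is a proper morphism, since $\Mbar_{h,0}(D/Y)$ is separated over $Y$. Hence $p$ is proper.

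Finally, $\beta$ bounds the degrees of $\phi$. The stable maps $\phi$ therefore lie in a stack of finite type and of Deligne--Mumford type over $\mf M_{h,\gamma}$. So the orders of their automorphism groups are bounded.
\end{proof}

\begin{lemma}\label{lem:cartesian}
For $M=\Mbar_{g,0}(X,\beta)$ there is an isomorphism
\[
M^G\cong\coprod_{h\leq g,\ \gamma}\mf P^G_{h,\gamma,\beta}\times_{\mf M_{h,\gamma}}\Mbar_{h,0}(X,\gamma).
\]
The obstruction theory of each piece relative to $\mf P^G_{h,\gamma,\beta}$ is the pullback of the obstruction theory of $\Mbar_{h,0}(X,\gamma)$ relative to $\mf M_{h,\gamma}$.
\end{lemma}

\begin{proof}
A $G$-invariant map $C\to X$ is the same as a map $C/G\to X$. Label each component of $C/G$ by its class in $X$. Condition (1) says exactly that $C\to X$ is stable, and condition (2) records its class. A map from $C/G$ with the given labels is constant on the components labelled $0$. It therefore factors uniquely through a stable map $f:D\to X$, also in families. This gives the isomorphism.

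The obstruction theory of $M$ relative to $\mf M_g$ is dual to $R\Gamma(C,\phi^*f^*T_X)$. That of $M^G$ relative to $\mf M_g^G$ is its invariant part. Since $(R\phi_*\mc O_C)^G=\mc O_D$, the projection formula identifies the invariant part with $R\Gamma(D,f^*T_X)$.
\end{proof}

\subsection{Integration along the fibres}

We use the Gysin formalism for rational Borel--Moore homology of stacks \cite{Kh}. A proper morphism $p$ of Deligne--Mumford type between smooth Artin stacks has a Gysin map $p_!$ on rational cohomology, which commutes with smooth base change. It also has a refined pullback $p^!$. By base change and functoriality of virtual classes, in a fibre product as in Lemma~\ref{lem:cartesian} the virtual class is $p^![\Mbar_{h,0}(X,\gamma)]^\vir$.

Write $\widehat{\mf P}^G_{h,\gamma,\beta}$ for the base change of $\mf P^G_{h,\gamma,\beta}$ to $\mf B_{h,\gamma}$, and again $p$ for its projection. For cohomology classes $\eta$ on these stacks, the projection formula gives
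\begin{equation}\label{eq:push}
\int_{[M^G]^\vir}\eta=\sum_{h,\gamma}\int_{[\Mbar_{h,0}(X,\gamma)]^\vir}p_!\,\eta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $n=4$ and $g\in\{0,1\}$. On $\widehat{\mf P}^G_{h,\gamma,\beta}$ consider the $G$-equivariant perfect complex
\[
\mathbb T=T_{\mf M_g}\oplus R\pi_*\phi^*V,
\]
where $\pi$ is now the universal curve $C$. Its pullback to $M^G$ has the same equivariant $K$-theory class as the virtual tangent bundle of $M$.

Let $P_{G,\tau}$ be the polynomials of Theorem~\ref{thm:fixed} for $d=1-g$. Let $\eta_G$ be the class obtained by evaluating $P_{G,\tau}$ on the isotypic parts of $\mathbb T$, on each component where these have ranks $\tau$. Define
\[
\Theta_{h,\gamma,\beta}=\sum_Gp_!\,\eta_G\in H^*(\mf B_{h,\gamma}).
\]
The sum is finite by Lemma~\ref{lem:proper}(1). Theorem~\ref{thm:fixed}, Proposition~\ref{prop:chart} and \eqref{eq:push} give
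\begin{equation}\label{eq:Theta}
I_g(\beta)=\sum_{h\leq g,\ \gamma}\int_{[\Mbar_{h,0}(X,\gamma)]^\vir}\Theta_{h,\gamma,\beta}.
\end{equation}
Only the part of $\Theta_{h,\gamma,\beta}$ in degree $2-2h$ contributes, and we discard the rest. These classes depend only on the monoid. By Lemma~\ref{lem:proper}(2) they satisfy
\begin{equation}\label{eq:natural}
\Theta_{h,\gamma,\beta}\big|_{\mf B_{h,\gamma'}}=\sum_{\iota(\beta')=\beta}\Theta_{h,\gamma',\beta'} .
\end{equation}

\smallskip
\noindent\emph{Quotients of genus one.}
Here $g=1$, and $\Theta_{1,\gamma,\beta}$ is a rational number by Lemma~\ref{lem:cohomology}. For the monoid $\N$, put $b_k=\Theta_{1,1,k}$. Apply \eqref{eq:natural} to the homomorphism $1\mapsto\gamma$. It shows that $\Theta_{1,\gamma,\beta}=b_k$ if $\beta=k\gamma$, and that $\Theta_{1,\gamma,\beta}=0$ if $\beta$ is not a multiple of $\gamma$. So the terms of \eqref{eq:Theta} with $h=1$ add up to $(b*N_1)(\beta)$.

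A genus one stable map of degree one to a smooth genus one curve is an isomorphism. Hence only the trivial group contributes to $b_1$, and $b_1=1$.

\smallskip
\noindent\emph{Quotients of genus zero.}
For the monoid $\N$, the stack $\mf B_{0,1}$ contains only smooth curves. So $\Theta_{0,1,k}=a_k\kappa$ for a unique $a_k\in\Q$.

For the monoid $\N^2$, the stack $\mf B_{0,(1,1)}$ has a single boundary divisor $\Delta$. It has degree one on the family of curves obtained by blowing up a point of $\PP^1\times\PP^1$, with $V$ trivial. By Lemma~\ref{lem:cohomology}, $\kappa$ and $\Delta$ therefore form a basis of $H^2(\mf B_{0,(1,1)})$. Let $C_{k,l}$ be the coefficient of $\Delta$ in $\Theta_{0,(1,1),(k,l)}$. Exchanging the generators of $\N^2$ shows that $C_{k,l}=C_{l,k}$.

For general $A$, use Lemma~\ref{lem:cohomology} to write $\Theta_{0,\gamma,\beta}$ as a combination of $\kappa$ and the $\Delta_{\gamma_1,\gamma_2}$. The coefficient of $\kappa$ is found by applying \eqref{eq:natural} to $1\mapsto\gamma$. To find the coefficient of $\Delta_{\gamma_1,\gamma_2}$, apply \eqref{eq:natural} to $(k,l)\mapsto k\gamma_1+l\gamma_2$. The corresponding \'etale morphism pulls $\Delta_{\gamma_1,\gamma_2}$ back to $\Delta$, and misses the other boundary divisors. The result is
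\[
\Theta_{0,\gamma,\beta}=\Big(\sum_{k:\,k\gamma=\beta}a_k\Big)\kappa
+\sum_{\{\gamma_1,\gamma_2\}}\Big(\sum_{k,l:\,k\gamma_1+l\gamma_2=\beta}C_{k,l}\Big)\Delta_{\gamma_1,\gamma_2}.
\]
By \eqref{eq:integrals}, the terms of \eqref{eq:Theta} with $h=0$ add up to
\[
\sum_{k\gamma=\beta}a_kN_{0,\gamma}(c_2)+\frac12\sum_{k\gamma_1+l\gamma_2=\beta}C_{k,l}\,N_{0,\gamma_1}\cdot N_{0,\gamma_2}.
\]
This is a quadratic expression, which we call $Q_g$.

It remains to find $a_1$ when $g=0$. A genus zero stable map of degree one to $\PP^1$ is an isomorphism. So only the trivial group contributes, and $\Theta_{0,1,1}=\frac12c_1(\mathbb T)$. On the stack of bundles over a fixed $\PP^1$, Grothendieck--Riemann--Roch gives $c_1(\mathbb T)=\pi_*\ch_2(V)=-\kappa$. Hence $a_1=-\frac12$.
\end{proof}

\section{Calabi--Yau varieties of higher dimension}\label{sec:higher}

To prove Theorem~\ref{thm:B}, we pass to a cover of degree $24$ on which quotients of genus zero do not occur.

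The Eisenstein series of weights four and six define sections $g_4$ of $\lambda^4$ and $g_6$ of $\lambda^6$ on $\Mbar_{1,1}$, with no common zero. Choosing a smooth point of a prestable genus one curve and stabilizing does not change its Hodge line. So these sections can be pulled back to the stack of prestable curves with one marked point. They do not depend on the point, since this holds on the dense locus of smooth curves. Hence they descend to $\mf M_1$.

Let $(X,A)$ be a Calabi--Yau pair of dimension $n\geq3$. Let $\mc D=(\mc U,\mc E,\mc S)$ be a chart for $M=\Mbar_{1,0}(X,\beta)$ as in Proposition~\ref{prop:chart}. After shrinking $\mc U$, extend $\lambda$, $g_4$ and $g_6$ over it. Define $\widetilde{\mc D}$ to be the total space of $\lambda\oplus\lambda$, with the bundle $\mc E\oplus\lambda^4\oplus\lambda^6$ and the section
\[
(x,\xi_1,\xi_2)\mapsto\big(\mc S(x),\ \xi_1^4-g_4(x),\ \xi_2^6-g_6(x)\big).
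\]
It is compact of virtual dimension zero. Put $\widetilde I(\beta)=I(\widetilde{\mc D})\in\Z$.

\begin{lemma}\label{lem:cover}
There is a sequence $\widetilde b$, depending only on $n$, such that $\widetilde I=\widetilde b*N_1$ on every Calabi--Yau pair of dimension $n$.
\end{lemma}

\begin{proof}
On each component of $M^G$, the group $G$ acts on $\lambda$ by a character. Since $H^1(C,\mc O)^G=H^1(C/G,\mc O)$, this character is trivial exactly when $C/G$ has genus one.

If the character is nontrivial, a fixed point has $\xi_1=\xi_2=0$. It cannot be a zero of the section, because $g_4$ and $g_6$ have no common zero. Over the other components, $[\widetilde{\mc D}^G]^\vir$ pushes forward to $24\,[M^G]^\vir$, since $(\xi_1,\xi_2)\mapsto(\xi_1^4,\xi_2^6)$ has degree $24$. The virtual tangent bundle is changed by adding $2\lambda-\lambda^4-\lambda^6$, which is pulled back from $\mf M_1$.

Thus Theorem~\ref{thm:fixed} and \eqref{eq:push} express $\widetilde I(\beta)$ in the form \eqref{eq:Theta}, with only the terms $h=1$ and with classes satisfying \eqref{eq:natural}. The argument for quotients of genus one in the proof of Theorem~\ref{thm:C} used only the connectedness of $\mf B_{1,\gamma}$, which holds for all $n$. It gives the lemma.
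\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
On the elliptic model of dimension $n$, the stack $M$ is finite and its automorphisms act trivially on $\lambda$. So the characteristic numbers of $\widetilde{\mc D}$ are $24$ times those of $\mc D$, and $\widetilde I=24I_1$ by Theorem~\ref{thm:fixed}. By Lemma~\ref{lem:cover} and Proposition~\ref{prop:elliptic}, $\widetilde b*s=24u$, where $u_d=I_1(d)$ is an integer sequence with $u_1=1$.

Now let $X$ be projective. The function $24\,s^{-1}*N_1=u^{-1}*\widetilde I$ is integer valued. We have $s=r*\mathbf 1$, where $r_d=1/d$ and $\mathbf 1$ is the constant sequence. Hence $24N_1=r*F$ for an integer valued function $F$. It follows that
\[
\exp\Big(24\sum_\beta N_{1,\beta}q^\beta\Big)=\prod_\beta(1-q^\beta)^{-F(\beta)},
\]
and the right side has integer coefficients.
\end{proof}

\appendix

\section{Derived orbifold charts from obstruction theories}\label{app}

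We prove Proposition~\ref{prop:chart}. The construction is in the spirit of Siebert's comparison of virtual classes \cite{Sie}.

The proper stack $M$ is a global quotient, and it admits a closed embedding in a smooth Deligne--Mumford stack $U$ \cite[Appendix A]{GP}. Its coherent sheaves are quotients of vector bundles. Let $\mc I$ be its ideal in $U$. We can represent the obstruction theory by a map of complexes
\[
[E^{-1}\to E^0]\longrightarrow[\mc I/\mc I^2\to\Omega_U|_M],
\]
where $E^{-1}$ and $E^0$ are vector bundles. After adding an acyclic complex, both components of this map are surjective.

Let $\partial:E_0\to E_1$ be the dual complex, and let $\mf C$ be the normal cone of $M$ in $U$. Then $T_U|_M$ is a subbundle of $E_0$, and there is a map $j:\mf C\to E_1$. The map $(c,v)\mapsto j(c)+\partial v$ identifies $(\mf C\times_ME_0)/T_U$ with the Behrend--Fantechi cone in $E_1$. The virtual class is the intersection of this cone with the zero section \cite{BF,GP}. Choose a continuous complex complement $F$ to $T_U|_M$ in $E_0$. The cone, with its fundamental class, is then identified with $\mf C\times_MF$.

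Extend $E_1$, $F$ and $\partial|_F$ to a neighborhood $U'$ of $M$ in the orbifold underlying $U$, and give the bundles smooth structures. Locally, $E^{-1}\to\mc I/\mc I^2$ lifts to a holomorphic section, with coefficients in $\mc I$, of a holomorphic extension of $E_1$. Identify these local extensions with the global one by isomorphisms that are the identity along $M$. A partition of unity then combines the local sections into a continuous section $\zeta$ of $E_1$. Define
\[
\mc U=\text{the total space of }F\to U',\qquad\mc E=E_1,\qquad\mc S(x,v)=\zeta(x)+\partial v .
\]
By construction, $T\mc U-\mc E$ restricts to $E_0-E_1$ on $M$.

Consider the deformation of $U$ to the normal cone $\mf C$, with parameter $t$. If $f$ is a local section of $\mc I$, then $f/t$ is holomorphic on this deformation. Hence the section
\[
\mc S_t(x,v)=t^{-1}\zeta(x)+\partial v=t^{-1}\mc S(x,tv)
\]
extends continuously to $t=0$, where it equals $(c,v)\mapsto j(c)+\partial v$. The latter vanishes only on $M$.

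We claim that near $M$ the section $\mc S$ also vanishes only on $M$. Suppose that $(x_i,v_i)\notin M$ are zeros converging to a point of $M$. Let $f_1,\dots,f_k$ be local generators of $\mc I$ there, and put $t_i=|v_i|+\sum_l|f_l(x_i)|$. A subsequence of $(x_i,t_i,v_i/t_i)$ converges to a point of $\mf C\times_MF$ outside $M$ at which $\mc S_0$ vanishes. This is a contradiction.

After shrinking, $\mc D=(\mc U,\mc E,\mc S)$ is therefore a compact derived orbifold with zero set $M$. The family $\mc S_t$ shows that its localized Euler class equals that of $\mc S_0$ on the cone, which is $[M]^\vir$.

Finally, restricting all these data to $U^G$ and taking invariant parts gives data of the same kind for $M^G\subset U^G$ and its obstruction theory. The same argument then gives $[\mc D^G]^\vir=[M^G]^\vir$. \qed

\end{document}
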